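\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}
\newtheorem{pt}[defn]{}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\Fhat}{\widehat{F_2}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
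\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Stab}{Stab}

\title[Modular curves and alternating level structures]{Every Modular Curve is a Moduli Space of Alternating Level Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen showed that every modular curve, congruence or not, is a quotient of a geometric component of the stack $\mM(G)$ of elliptic curves with $G$-structure, for some finite group $G$. We show that no quotient is needed, that $G$ can be taken to be alternating, and that the arithmetic model can be prescribed. Precisely, every finite \'etale cover of the moduli stack of elliptic curves over $\QQ$ is, for infinitely many $n$, isomorphic over $\QQ$ to a union of connected components of $\mM(A_n)$. In particular, every curve over a number field is birational, over that same field, to a fine moduli scheme of elliptic curves with $A_n$-structure.
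\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $G$ be a finite 2-generated group. In \cite{Che18}, Chen studied the stack $\mM(G)$ of elliptic curves with a \emph{$G$-structure}, that is, roughly, with a connected $G$-Galois cover unramified away from the origin. It is finite \'etale over the moduli stack $\mM(1)$ of elliptic curves, with geometric fiber $\Surj(F_2,G)/\Inn(G)$. Over $\CC$, the component through a class $[\varphi]$ is the modular curve $[\hH/\Gamma_{[\varphi]}]$, where $\Gamma_{[\varphi]}$ is the stabilizer of $[\varphi]$ in $\SL_2(\ZZ)\subset\Out(F_2)$.

Using a theorem of Asada \cite{Asa01}, Chen proved that every finite index subgroup $\Gamma\le\SL_2(\ZZ)$ contains some $\Gamma_{[\varphi]}$ as a normal subgroup \cite[\S3.4]{Che18}. Hence $\hH/\Gamma$ is a \emph{quotient} of a component of some $\mM(G)_\CC$. The recent survey \cite{Che25} also states the result in terms of quotients. This interpretation has three limitations. It involves an equivalence relation on $G$-structures which must be supplied from $\Gamma$, the group $G$ is not controlled, and neither is the number field over which one obtains a model. This leaves the following question.
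\begin{center}
\emph{Which modular curves, with which arithmetic models, are components of some $\mM(G)$?}
\end{center}

Several partial answers are known over $\CC$, for structures taken modulo all of $\Aut(G)$. Ellenberg and McReynolds \cite{EM12} showed that every finite index $\Gamma$ with $\{\pm1\}\le\Gamma\le\Gamma(2)$ is a Veech group, in the spirit of the theorem of Diaz, Donagi and Harbater \cite{DDH89} that every curve over $\Qbar$ is a Hurwitz space. For general $\Gamma$ one has to use perfect groups, since a quotient $\ZZ/p\ZZ$ of $G$ forces $\Gamma_{[\varphi]}$ into a conjugate of $\Gamma_1(p)$. Already the case $\Gamma=\SL_2(\ZZ)$ is recent. Chen, Lubotzky and Tiep \cite{CLT} proved that $\mathrm{PSL}_3(\FF_q)$ and $\mathrm{PSU}_3(\FF_q)$ are characteristic quotients of $F_2$ for $q\ge7$, disproving two conjectures of \cite{Che18}. They asked whether an alternating group can occur, and Hanany \cite{Han25} showed that infinitely many do.

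We show that every modular curve occurs, with every one of its models, and that alternating groups suffice.

\subsection{Overview}
\subsubsection{Results}
From now on our stacks are over $\QQ$. Let $\mM(G)^{\mathrm{abs}}$ be the cover of $\mM(1)$ with fiber $\Surj(F_2,G)/\Aut(G)$.

\begin{thm*}[\ref{thm_main}]
There is an infinite set $\nN$ of positive integers with the following property. Let $\yY\to\mM(1)$ be any finite \'etale cover over $\QQ$. For all but finitely many $n\in\nN$, there is an open and closed immersion
$$\yY\hookrightarrow\mM(A_n)$$
over $\mM(1)$, whose composition with $\mM(A_n)\to\mM(A_n)^{\mathrm{abs}}$ is again an open and closed immersion.
\end{thm*}

Every union of components of an $\mM(G)$ is finite \'etale over $\mM(1)$, so the class of covers in the theorem cannot be enlarged. Note that $\yY$ need not be connected, and that the immersion respects the action of $G_\QQ:=\mathrm{Gal}(\Qbar/\QQ)$. We record a geometric and an arithmetic consequence.

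\begin{cor*}[\ref{cor_groups}]
Let $\Gamma\le\SL_2(\ZZ)$ have finite index. For infinitely many $n$ there is a surjection $\varphi:F_2\to A_n$ with $\Gamma=\Gamma_{[\varphi]}=\Stab_{\SL_2(\ZZ)}(\ker\varphi)$.
\end{cor*}

\begin{cor*}[\ref{cor_curves}]
Let $X$ be a smooth projective geometrically connected curve over a number field $K$. Some dense open subscheme of $X$ is a connected component of $\mM(A_n)$ for infinitely many $n$. In particular, every number field is the field of definition of a geometric component of some $\mM(A_n)$.
\end{cor*}

We do not prove that all sufficiently large $n$ work; see Remark \ref{remark_all_n}. The classification of finite simple groups is used once, through the fact that a 6-transitive finite permutation group contains the alternating group.

\subsubsection{The construction}
In \S\ref{s_pointed} we attach to each point $y$ of $\yY$ a cover $f:X_y\to E$ of the underlying elliptic curve, with an unramified point $o$ above the origin. The point $y$ can be read off from the ramification indices of $f$. The monodromy group of $f$ is not controlled.

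We then replace $f$ by a second cover of $E$. Its fiber over $t$ is a set of degree $k$ covers of $X_y$, branched at $o$ and along $([\ell]\circ f)^{-1}(t)$. Only a small subgroup of the braid group of $X_y$ acts on this set as $t$ moves, and the main difficulty is to show that this subgroup is enough. When $\ell$ is large, $o$ lies at the center of a large flat disc, in which moving all the other branch points at once is the same as moving $o$. This lets us recover one further braid, the twist of $o$ around a single neighbor, from the action of $F_2$ (Proposition \ref{prop_words}). With that twist we show in \S\ref{s_construction} that the monodromy contains the alternating group, and that the second cover remembers the ramification of $f$. The facts about Hurwitz spaces that we need are proved in \S\ref{s_hurwitz}. They include a parity statement, which gives $A_n$-structures over $\yY$ itself and not just over a double cover.

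The use of nonlinear braid actions to produce invariant alternating quotients of $F_2$ is due to Hanany \cite{Han25}, who works with $B_4$ and $\mathrm{PSL}_2(\FF_p)$. Cutting down a stabilizer by means of ramification is an idea found in \cite{DDH89,EM12}. Proposition \ref{prop_full} is a variant of theorems of Dunfield and Thurston \cite[Theorem 7.4]{DT06} and of Roberts and Venkatesh \cite{RV15}, and we prove it by their method.

\section{Setup}
In this section we fix notation and recall the arithmetic form of Asada's theorem.

We say that a group acts \emph{fully} on a finite set $\Omega$ if its image contains $\Alt(\Omega)$. If $|\Omega|\ge5$, then every nontrivial subgroup of $\Sym(\Omega)$ normalized by $\Alt(\Omega)$ contains $\Alt(\Omega)$, and the centralizer of $\Alt(\Omega)$ is trivial. We use these facts without comment.

\subsection{Fundamental groups and $G$-structures}\label{ss_groups}
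As a base point of $\mM(1)$ we take $E=\CC/\ZZ[i]$, with quotient map $u:\CC\to E$ and origin $O$. Put $E^\circ=E-O$, $z_0=(1+i)/10$ and $t_0=u(z_0)$. The topological fundamental group $F_2=\pi_1(E^\circ,t_0)$ is free on the straight horizontal and vertical loops $a,b$. Let $c\in F_2$ be the image of the positively oriented circle $|z|=|z_0|$.

Let $\eE\to\mM(1)$ be the universal elliptic curve and $\eE^\circ$ the complement of its zero section. The \'etale fundamental groups $\Lambda=\pi_1(\mM(1))$ and $\Pi=\pi_1(\eE^\circ)$ fit into exact sequences
$$1\to\Fhat\to\Pi\to\Lambda\to1,\qquad 1\to\widehat{\SL_2(\ZZ)}\to\Lambda\to G_\QQ\to1.$$
Finite \'etale covers of $\mM(1)$ correspond to finite $\Lambda$-sets, and open and closed immersions to injective maps. The stack $\mM(G)$ corresponds to $\Surj(\Fhat,G)/\Inn(G)$, on which $\Lambda$ acts through $\Out(\Fhat)$ and $\SL_2(\ZZ)$ acts in the usual way \cite[\S3.2]{Che18}. In particular, a $G$-torsor on $\eE^\circ_\yY$ with connected geometric fibers over $\yY$ defines a map $\yY\to\mM(G)$.

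\begin{pt}\label{pt_belyi}
The Legendre family gives a finite \'etale map $\PP^1_\QQ-\{0,1,\infty\}\to\mM(1)$ \cite[4.6.2]{KM85}. By Belyi's theorem \cite{Bel79}, a smooth projective curve over a number field $K$ has a finite map to $\PP^1$, defined over $K$ and unramified outside $0,1,\infty$. So it has a dense open subscheme which is finite \'etale over $\mM(1)$.
\end{pt}

Asada's theorem \cite{Asa01} says that $\widehat{\SL_2(\ZZ)}\to\Out(\Fhat)$ is injective. The following extension is known (cf.\ \cite[\S6]{HM11}).

\begin{lemma}\label{lemma_faithful}
The map $\Lambda\to\Out(\Fhat)$ is injective.
\end{lemma}
\begin{proof}
The kernel meets the normal subgroup $\widehat{\SL_2(\ZZ)}$ trivially, so it centralizes it. Hence the image $\sigma\in G_\QQ$ of an element of the kernel takes every finite \'etale cover of $\mM(1)_{\Qbar}$ to an isomorphic one. By \ref{pt_belyi}, $\sigma$ fixes the $j$-invariant of every genus one curve over $\Qbar$. So $\sigma=1$, and the kernel is trivial.
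\end{proof}

\subsection{Inertia subgroups}\label{ss_inertia}
Let $I$ be the closure of $\langle c\rangle$ in $\Fhat$, and let $\iI$ be the set of its conjugates. The group $\Pi$ acts on $\iI$ by conjugation. We recall two standard facts (cf.\ \cite[\S1]{Moc07}).
\begin{itemize}
\item[(i)] We have $I\cap hIh^{-1}=1$ for $h\in\Fhat-I$. Thus $\iI=\Fhat/I$, and for $N\le\Fhat$ open, $N\backslash\iI$ is the set of punctures of the corresponding cover of $E^\circ$.
\item[(ii)] Let $N\le\Fhat$ be open and normal in $\Pi$, and let $p$ be a prime. The classes $[P]\in N^{\mathrm{ab}}/p$ of small loops around the punctures satisfy only the relation $\sum_P[P]=0$. For $\sigma\in\Pi$ we have $\sigma[P]=\chi(\sigma)[\sigma P]$, where $\chi$ is the cyclotomic character.
\end{itemize}
Let $D$ be the normalizer of $I$ in $\Pi$. Then $\Pi=\Fhat D$ and $D\cap\Fhat=I$, so $D/I=\Lambda$.

\begin{lemma}\label{lemma_inertia}
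The group $\Pi$ acts faithfully on $\iI$.
\end{lemma}
\begin{proof}
By (i) the kernel meets $\Fhat$ trivially, so it centralizes $\Fhat$. By Lemma \ref{lemma_faithful} it is contained in $\Fhat$, and hence is trivial.
\end{proof}

\section{Pointed covers}\label{s_pointed}
In this section we encode an arbitrary finite $\Lambda$-set in the ramification of covers of $E$.

\subsection{The ramification function}
\begin{defn}
A \emph{pointed cover} of $E$ is a triple $(X,f,o)$, where $X$ is a smooth connected projective curve, $f:X\to E$ is finite and unramified over $E^\circ$, and $o\in f^{-1}(O)$ is a point at which $f$ is unramified. Pointed covers correspond to open subgroups $H\le\Fhat$ containing $I$. The \emph{ramification function} of the pointed cover is
$$e_H:\iI\to\ZZ,\qquad e_H(J)=[J:J\cap H].$$
\end{defn}

\begin{pt}\label{pt_meaning}
Let $\gamma$ be a loop in $E^\circ$ based near $O$. Its lift to $X$ starting near $o$ ends near some point of $f^{-1}(O)$. The function $e_H$ records, for every $\gamma$, the ramification index of $f$ at that point. Since $F_2$ is dense in $\Fhat$, these indices determine $e_H$.
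\end{pt}

\begin{pt}\label{pt_family}
The group $\Lambda=D/I$ acts on pointed covers by conjugating $H$. Let $\yY\to\mM(1)$ be finite \'etale with fiber $Y$. An equivariant map $y\mapsto H_y$ gives a family of pointed covers of $\eE_\yY$, as follows. We may assume that $\yY$ is connected. Choose $y\in Y$, and let $D_y\le D$ be its stabilizer. The open subgroup $H_yD_y\le\Pi$ defines a finite \'etale cover of $\eE^\circ_\yY$ whose fibers over $Y$ are the given covers of $E^\circ$. By Abhyankar's lemma, the normalization of $\eE_\yY$ in this cover is a smooth proper curve over $\yY$. The point $o$ is fixed by $D_y$, so it extends to a section.
\end{pt}

\subsection{Encoding a finite \'etale cover}
\begin{prop}\label{prop_seeds}
Let $Y$ be a finite $\Lambda$-set. There is an equivariant map $y\mapsto(X_y,f_y,o_y)$ from $Y$ to the set of pointed covers such that
\begin{itemize}
\item[(1)] distinct elements of $Y$ give distinct ramification functions;
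\item[(2)] all $f_y$ have the same degree, and all $X_y$ have the same genus $g\ge3$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{lemma_inertia} and compactness, there is an open $N_0\le\Fhat$, normal in $\Pi$, such that $\pP_0:=N_0\backslash\iI$ has at least four elements and every element of $\Pi$ acting trivially on $\pP_0$ acts trivially on $Y$. Let $\pP_0'$ be the complement in $\pP_0$ of the class of $I$, and put $s=|\pP_0'|\ge3$. For a large prime $p$, let $N$ be the kernel of $N_0\to N_0^{\mathrm{ab}}/p$. The subgroup $NI$ defines a $\Lambda$-invariant pointed cover $X_*$, whose fiber over $O$ is the $\Lambda$-set
$$\pP=NI\backslash\iI=NI\backslash\Fhat/I.$$

Put $M=N_0/N(N_0\cap I)$. Two elements of $N_0$ have the same image in $\pP$ if and only if their images in $M$ are conjugate under $I$. Indeed, if $h,h'\in N_0$ and $h'\in Njhj'$ with $j,j'\in I$, then $h'\in N(jhj^{-1})(jj')$ and $jj'\in N_0\cap I$; the converse is clear. So we have an equivariant injection $I\backslash M\to\pP$.

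By \S\ref{ss_inertia}(ii), $M$ contains the submodule $M_1=\FF_p^{\pP_0'}/(\text{constants})$, on which $D$ acts through a homomorphism
$$D\to\Sym(\pP_0')\times\FF_p^\times .$$
Let $D_0$ be its kernel, and put $\bar\Lambda=D/ID_0$. This is a finite quotient of $\Lambda$ through which the action on $Y$ factors. It is nontrivial, since it surjects onto $\FF_p^\times$.

The space $M_1$ has dimension $s-1\ge2$, and no nontrivial permutation acts on it as a scalar. A vector with nontrivial stabilizer in $\Sym(\pP_0')\times\FF_p^\times$ lies in an eigenspace of a nontrivial permutation, so there are $O(p^{s-2})$ such vectors. The number of free orbits therefore tends to infinity with $p$. Choose $p$ so that there are at least $|Y|$ of them. If $v$ lies in a free orbit, the stabilizer in $D$ of the point $Iv\in I\backslash M$ is $ID_0$. Hence $\pP$ contains at least $|Y|$ distinct orbits isomorphic to $\bar\Lambda$.

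With the diagonal action, $\bar\Lambda\times Y$ is a free $\bar\Lambda$-set with $|Y|$ orbits, so it embeds equivariantly in $\pP$. The image does not contain the marked point, which is fixed by $\Lambda$. Let $\Sigma_y\subset\pP$ be the image of $\bar\Lambda\times\{y\}$. These sets are disjoint, have the same size $|\bar\Lambda|\ge2$, and depend equivariantly on $y$.

Let $X_y\to X_*$ be the maximal abelian cover of exponent 2 unramified outside $\Sigma_y$, with a point above the marked point of $X_*$. Its subgroup $H_y\le NI$ depends equivariantly on $y$. If $g_*\ge1$ is the genus of $X_*$, this cover has degree $2^{2g_*+|\bar\Lambda|-1}\ge8$, and it has ramification index 2 above every point of $\Sigma_y$. The Riemann--Hurwitz formula gives (2). The function $e_{H_y}/e_{NI}$ equals 2 on the preimage of $\Sigma_y$ in $\iI$ and 1 elsewhere, which gives (1).
\end{proof}

\section{Hurwitz sets}\label{s_hurwitz}
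Throughout this section $k\ge13$ is a prime with $k\equiv1\pmod3$. Let $C\subset A_k$ be the class of double transpositions. Let $C'$ be one of the two $A_k$-classes of $k$-cycles; conjugation by an odd permutation interchanges the two. By a theorem of Jordan, a primitive group of degree greater than 8 containing a double transposition contains the alternating group \cite[\S3.3]{DM96}. Since $k$ is prime, any element of $C$ and any element of $C'$ together generate $A_k$.

\subsection{Full monodromy}
Let $S$ be a compact connected oriented surface of genus $g\ge0$ with one boundary circle, on which we put the base point. Let $P$ be a set of $r$ interior points, and let $x\notin P$ be another interior point. The group $\pi_1(S-P-x)$ is free on standard generators $\alpha_i,\beta_i,\xi,\eta_j$, where $\xi$ goes around $x$, the $\eta_j$ go around the points of $P$, and the boundary loop is $\prod_i[\alpha_i,\beta_i]\,\xi\,\eta_1\cdots\eta_r$.

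Let $\Theta$ be the set of homomorphisms $\rho$ from this group to $A_k$ with $\rho(\xi)\in C'$ and all $\rho(\eta_j)\in C$. For $r\ge1$ they are surjective. For $s\in A_k$, let $\Theta_s$ be the set of those which send the boundary loop to $s$. The centralizer $Z_s$ of $s$ in $A_k$ acts freely on $\Theta_s$ by conjugation.

Let $B$ be the fundamental group of the space of configurations $(P,x)$. It acts on each $\Theta_s$, commuting with $Z_s$. Moving only $x$ gives a normal subgroup of $B$, the image of $R:=\pi_1(S-P,x)$. A \emph{meridian} is an element of $R$ which follows a path from $x$ towards a point of $P$, circles it once positively, and returns. The meridians form one conjugacy class of $B$. We write $T_\delta$ for the meridian along an embedded arc $\delta$. In generators adapted to $\delta$, it conjugates $\rho(\xi)$ and $\rho(\eta_1)$ by $\rho(\xi\eta_1)^{\pm1}$ and leaves the other values unchanged.

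We use the Conway--Parker theorem in the following form.

\begin{thm}[{\cite[Theorem 3.1]{Woo21}}]\label{thm_CP}
Let $A$ be a finite group generated by a conjugacy class $K$, and let $U$ be the group with generators $[y]$ for $y\in K$ and relations $[y][z][y]^{-1}=[yzy^{-1}]$. For $r$ large, two tuples in $K^r$ which generate $A$ lie in the same orbit of the Artin braid group if they have the same product $[y_1]\cdots[y_r]$ in $U$.
\end{thm}

\begin{lemma}\label{lemma_CP}
For $r$ large, two $r$-tuples of elements of $C^6$ which generate $A_k^6$ and have the same product lie in the same orbit of the Artin braid group.
\end{lemma}
\begin{proof}
Take $A=A_k^6$ and $K=C^6$. The group $U$ is a central extension of $A$ with abelianization $\ZZ$, so it suffices to show that $[U,U]\to A$ is injective. Now $[U,U]$ is a perfect central extension of $A$, hence a quotient of the universal one, $(2.A_k)^6$. Let $y\in K$ have all entries $(12)(34)$, and let $z$ be obtained from $y$ by changing the $i$th entry to $(13)(24)$. Then $[y]$ and $[z]$ commute, and therefore so do any lifts of $y,z$ to $[U,U]$. On the other hand, the Klein four-group of $A_4$ lifts to a quaternion group in $2.A_k$. So the commutator of lifts of $y,z$ to $(2.A_k)^6$ generates the $i$th factor of the center. Thus the whole center maps trivially to $[U,U]$.
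\end{proof}

\begin{prop}\label{prop_full}
The size of $\Theta_s/Z_s$ tends to infinity with $r$. There is an $r_0=r_0(k)$ such that for all $r\ge r_0$, all $g$ and all $s$, this size is at least $7$ and the following hold.
\begin{itemize}
\item[(1)] The order of a meridian acting on $\Theta_s/Z_s$ is divisible by $k$.
\item[(2)] If two embedded arcs $\delta,\delta'$ from $x$ to $P$ meet only at $x$, then $T_\delta$ and $T_{\delta'}$ act differently on $\Theta_s/Z_s$.
\item[(3)] The group $R$ acts fully on $\Theta_s/Z_s$.
\end{itemize}
\end{prop}
\begin{proof}
For all large $j$, every element of $A_k$ is a product of exactly $j$ elements of $C$. So the values of an element of $\Theta_s$ may be prescribed freely, within their classes, except on a bounded number of the $\eta_j$. This proves the assertions about size. It also shows that for $r$ large we may prescribe $\rho(\xi)$ and $\rho(\eta_1)$ and ask that $\rho(\eta_3),\dots,\rho(\eta_r)$ generate $A_k$. Two homomorphisms agreeing with such a $\rho$ on $\eta_3,\dots,\eta_r$ are conjugate only if they are equal.

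For (1), number the letters so that $\rho(\xi)=(1\,2\cdots k)$, and take $\rho(\eta_1)=(13)(24)$. Then $\rho(\xi\eta_1)$ is a $k$-cycle. The power $T_\delta^j$ fixes the class of $\rho$ if and only if $\rho(\xi\eta_1)^j$ centralizes $\langle\rho(\xi),\rho(\eta_1)\rangle=A_k$, that is, if and only if $k\mid j$.

For (2), use generators in the order $\eta_1,\xi,\eta_2,\eta_3,\dots$ adapted to the arc $\delta\cup\delta'$. Both twists fix the values on $\eta_3,\dots,\eta_r$. The twist $T_{\delta'}$ fixes $\rho(\eta_1)$, whereas $T_\delta$ does not, since $\rho(\xi)$ and $\rho(\eta_1)$ do not commute.

For (3), the image of $R$ is a normal subgroup of the image of $B$, nontrivial by (1). So it suffices to show that $B$ is 6-transitive on $\Theta_s/Z_s$ \cite[\S7.3]{DM96}. Let $\rho_1,\dots,\rho_6\in\Theta_s$ lie in distinct $Z_s$-orbits. If two had the same kernel, they would be conjugate by an element of $S_k$ preserving $C'$ and commuting with $s$, that is, by an element of $Z_s$. So the kernels are distinct, and by Goursat's lemma $\rho=(\rho_1,\dots,\rho_6)$ is a surjection onto $A=A_k^6$. Put $K=C^6$. We show that $B$ is transitive on the surjections $\rho$ onto $A$ which send each $\eta_j$ into $K$, send $\xi$ into $(C')^6$, and send the boundary loop to $(s,\dots,s)$.

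\smallskip
\textbf{Claim.} If $r>2|K|^2$, then by a braid which does not change the values on $\alpha_i,\beta_i,\xi$, we can arrange that every element of $K$ occurs among the $\rho(\eta_j)$ and that $\rho(\eta_1)$ is any prescribed element of $K$.
\smallskip

Indeed, some $y\in K$ occurs more than $2|K|$ times. The moves $(z,y)\mapsto(y,y^{-1}zy)$ bring $2|K|$ copies of $y$ to the front. The values on the remaining generators, among which $y$ still occurs, generate $A$. Group the first $2|K|$ points in adjacent pairs, and enclose one pair in a small disc. Since $y^2=1$, the boundary of this disc has trivial monodromy. Dragging the disc around a loop $\lambda$ therefore conjugates its two entries by $\rho(\lambda)^{\pm1}$ and changes no other value. So each of the $|K|$ pairs can be turned into any pair $(y',y')$ with $y'\in K$, which proves the claim.

Now cut $S$ along simple loops $\alpha_i,\beta_i,\xi$ meeting only at the base point, so that $P$ lies in a polygon. Move the first point of $P$ along the tail of $\eta_1$, then along the boundary of the polygon to the side $\alpha_i$, across that side, and back to its place through the polygon. This multiplies $\rho(\alpha_i)$ by $h\rho(\eta_1)h^{-1}$, where $h$ depends only on the values of $\rho$ on the sides. It does not change the values on $\xi$ or on the other handle generators. By the claim, the factor can be any element of $K$. The same applies to $\beta_i$. Since $K$ generates $A$, repeating these moves makes all $\rho(\alpha_i)$ and $\rho(\beta_i)$ trivial.

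Similarly, one of $T_\delta^{\pm1}$ replaces $\rho(\xi)$ by its conjugate under $\rho(\eta_1)$. Using the claim repeatedly, we bring $\rho(\xi)$ to a fixed element of the conjugacy class $(C')^6$. After one more use of the claim, the $\rho(\eta_j)$ generate $A$, and their product is fixed. Lemma \ref{lemma_CP} completes the proof.
\end{proof}

\begin{defn}
Let $X$ be a closed connected oriented surface, $P\subset X$ a nonempty finite set, and $x\in X-P$. We write $\Omega(X,P,x)$ for the set of isomorphism classes of degree $k$ covers of $X-P-x$ with monodromy group $A_k$, whose local monodromy is a $k$-cycle at $x$ and a double transposition at each point of $P$.
\end{defn}

Removing a small disc from $X$ identifies $\Omega(X,P,x)$ with $\Theta_1/Z_1$. So Proposition \ref{prop_full} applies to it.

\subsection{Powers of meridians on a disc}
The next statement concerns all of $\Theta$ at once, with no quotient by conjugation. This is what will allow us to use it inside a larger surface.

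\begin{prop}\label{prop_disc}
There is an $r_1=r_1(k)\ge r_0$ with the following property. Suppose that $S$ is a disc, $r\ge r_1$, and $L$ is a positive integer prime to $k$. Then for any two meridians $\mu,\mu'$, the element $\mu'\mu^{-1}$ acts on $\Theta$ as a product of $L$th powers of meridians.
\end{prop}
\begin{proof}
Let $\bar B$ be the image of $B$ in $\Sym(\Theta)$. The products of $L$th powers of meridians form a normal subgroup $N$ of this finite group. We first bound the order of $G=\bar B/N$ in terms of $k$, assuming $r\ge r_0$.

Let $V$ be the kernel of
$$\psi:\bar B\to\prod_s\Sym(\Theta_s/Z_s).$$
It preserves each of the free orbits of $Z_s$ on $\Theta_s$ and commutes with $Z_s$. So $V$ embeds in a direct power of $A_k$.

Let $\bar B^+$ be the preimage of $\prod_s\Alt(\Theta_s/Z_s)$. By Proposition \ref{prop_full}(1) and (3), $N$ acts fully on each $\Theta_s/Z_s$. Hence $N^+=N\cap\bar B^+$, which contains $[N,N]$, surjects onto each alternating factor. A subdirect product of nonabelian simple groups is the direct product of some of these factors, so it has no proper normal subgroup surjecting onto all of them. Therefore $\psi(N^+)=\psi(\bar B^+)$, and the image $G^+$ of $\bar B^+$ in $G$ is a quotient of $V$.

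The group $B$ is generated by one meridian and the Artin braid group of $P$, hence by three elements. Since $G/G^+$ is an elementary abelian 2-group, it has order at most 8. By Schreier's formula $G^+$ is generated by 17 elements, which we lift to $V$. Put $\kappa=|A_k|$. A group with 17 generators has at most $\kappa^{17}$ homomorphisms to $A_k$. So the subgroup of $V$ generated by the lifts has order at most $\kappa^{\kappa^{17}}$, and $|G|\le8\kappa^{\kappa^{17}}$.

Take $r_1$ larger than this bound. Choose $r$ arcs from $x$ to the points of $P$, meeting only at $x$. Two of the corresponding meridians have the same image in $G$. Any two pairs of such arcs are related by a homeomorphism of $(S,P,x)$ fixing the boundary, and hence by an element of $B$. So all $r$ meridians have the same image. They generate $R$, so $R$ has cyclic image in $G$. Every meridian is conjugate in $R$ to one of these $r$, and so all meridians have the same image in $G$.
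\end{proof}

\subsection{The sign character}
Let $\mM_{g,[m],1}$ be the moduli stack over $\QQ$ of triples $(X,P,x)$, where $X$ is a smooth projective geometrically connected curve of genus $g$, $P$ is an \'etale divisor of degree $m\ge1$, and $x$ is a point outside $P$. The sets $\Omega(X,P,x)$ are the geometric fibers of a finite \'etale cover of this stack, which we call the \emph{Hurwitz cover}.

\begin{lemma}\label{lemma_even}
For every $y\in A_k$, the number of pairs $(\alpha,\beta)\in A_k^2$ with $[\alpha,\beta]=y$ is even.
\end{lemma}
\begin{proof}
By the formula of Frobenius this number is $\sum_\psi\frac{|A_k|}{\psi(1)}\psi(y)$, summed over the irreducible characters of $A_k$. It suffices to show that each $|A_k|/\psi(1)$ is even. Suppose that one is odd, and let $\lambda$ be a partition of $k$ whose character $\chi_\lambda$ contains $\psi$ on restriction. Then $\chi_\lambda(1)$ is $\psi(1)$ or $2\psi(1)$, so the product $k!/\chi_\lambda(1)$ of the hook lengths of $\lambda$ is not divisible by 4. Thus $\lambda$ has at most one even hook length, and its 2-core has size $k$ or $k-2$. The size of a 2-core is a triangular number. But the prime $k>3$ is not triangular, and neither is $k-2\equiv2\pmod3$.
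\end{proof}

We also need the specialization theorem for stable curves (\cite{Sai97}, \cite[Example 2.5]{Moc07}), in the following form. Let $K$ be a field of characteristic 0, and consider a stable marked curve over $K[[q]]$ with smooth generic fiber. The geometric fundamental group of the generic fiber minus the marked points is the profinite fundamental group of a graph of groups on the dual graph of the geometric special fiber. This graph of groups is the completion of the van Kampen decomposition along the vanishing cycles. The absolute Galois group of $K((q))$ acts by automorphisms of the graph of groups, inducing its natural action on the dual graph.

\begin{prop}\label{prop_sign}
If $g\ge3$, the arithmetic fundamental group of $\mM_{g,[m],1}$ acts on $\Omega=\Omega(X,P,x)$ by even permutations.
\end{prop}
\begin{proof}
Choose disjoint one-holed tori $X_1,X_2\subset X-P-x$, and let $X_0$ be the closure of their complement in $X-P-x$. Consider the three equivalence relations on $\Omega$ given by isomorphism over $X_0$, over $X_0\cup X_1$, and over $X_0\cup X_2$.

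\smallskip
\textbf{Claim.} A permutation of $\Omega$ which preserves these three relations is even.
\smallskip

Fix a class of the first relation, represented by $\rho_0:\pi_1(X_0)\to A_k$. Since $\rho_0$ is surjective, the class is in bijection with the extensions of $\rho_0$ to $\pi_1(X-P-x)$. By van Kampen's theorem it is a product $\Omega_1\times\Omega_2$, where $\Omega_i$ is the set of pairs in $A_k$ with a given commutator. The other two relations are equality of the first and of the second coordinate. By Lemma \ref{lemma_even}, $|\Omega_1|$ and $|\Omega_2|$ are even. Suppose that our permutation moves this class through a cycle of $j$ classes. Its $j$th power acts on the class as a product $\sigma_1\times\sigma_2$, so its sign on the union of these classes is
$$(-1)^{(j-1)|\Omega_1||\Omega_2|}\,\mathrm{sgn}(\sigma_1)^{|\Omega_2|}\,\mathrm{sgn}(\sigma_2)^{|\Omega_1|}=1.$$
This proves the claim.

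The mapping class group of $(X,P,x)$ is generated by nonseparating Dehn twists and by half twists exchanging two points of $P$ \cite[\S4.4]{FM12}. As $g\ge3$, each generator has a conjugate supported in $X_0$, and so it is even by the claim. Hence the sign character is trivial on the geometric fundamental group, and factors through $G_\QQ$.

Now choose a smooth projective geometrically connected curve $X'$ of genus $g-2$ over $\QQ$, and let $K$ be the function field of $(X')^{m+3}$. The curve $X'_K$ has $m+3$ distinct rational points. Mark $m+1$ of them, and attach an elliptic curve at each of the other two. This stable marked curve deforms to one over $K[[q]]$ with smooth generic fiber, which is a $K((q))$-point of $\mM_{g,[m],1}$. We may take the vanishing cycles to be the boundaries of $X_1$ and $X_2$. The Galois group of $K((q))$ fixes the dual graph. By the specialization theorem it preserves the conjugacy classes of the subgroups belonging to $X_0$, $X_0\cup X_1$ and $X_0\cup X_2$, and hence it preserves the three relations. So it acts by even permutations. It surjects onto $G_\QQ$, because $\QQ$ is algebraically closed in $K((q))$. Thus the sign character is trivial.
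\end{proof}

\section{From pointed covers to $A_n$-structures}\label{s_construction}
In this section we work over $\CC$, and fundamental groups are topological. Fix an integer $e\ge1$ and a prime $k>4e$ as in \S\ref{s_hurwitz}. Put $L=((4e)!)^2$, which is prime to $k$. All pointed covers in this section are assumed to have ramification indices at most $e$.

\subsection{The construction}
Let $(X,f,o)$ be a pointed cover and $\ell\ge1$ an integer. Put $f_\ell=[\ell]\circ f$ and $P=f_\ell^{-1}(t_0)$. The map $f_\ell$ is unramified over $E^\circ$, and has the same ramification index as $f$ at every point of $X$. The open disc of radius $1/2$ about $O$ embeds in $E$ and lifts through $f$ to a disc about $o$. Rescaling gives an embedding
$$\iota:\{z\in\CC:|z|<\ell/2\}\hookrightarrow X,\qquad\iota(0)=o,\qquad f_\ell\circ\iota=u.$$

The sets $\Omega(X,f_\ell^{-1}(t),x)$ are the fibers of a covering space of the connected complex surface
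$$W=\{(t,x)\in E^\circ\times X:f_\ell(x)\ne t\}.$$
We write $\Omega_\ell(X)=\Omega(X,P,o)$ for the fiber over $(t_0,o)$. The group $\pi_1(W,(t_0,o))$ acts on it. The section $t\mapsto(t,o)$ makes $F_2$ a subgroup of $\pi_1(W)$, and the $F_2$-set $\Omega_\ell(X)$ is our second cover of $E^\circ$. Let $T\in\pi_1(W)$ be the meridian along the arc $\iota([0,z_0])$ in the fiber $\{t_0\}\times(X-P)$.

\subsection{Recovering the twist $T$}
\begin{lemma}\label{lemma_power}
The elements $c^L$ and $T^L$ act in the same way on $\Omega_\ell(X)$.
\end{lemma}
\begin{proof}
The braid traced out by $f_\ell^{-1}(t)$ as $t$ runs around $c$ is a product of commuting braids, supported in disjoint discs about the points of $f_\ell^{-1}(O)$. In the disc about $o$, one point of $P$ goes once around $o$, and this braid is $T$. In the disc about any other point, of ramification index $e'\le e$, there are $e'$ points of $P$, which rotate through the angle $2\pi/e'$. The $e'$th power of this rotation is a full twist. It conjugates the $e'$ local monodromies by their product, which moves at most $4e$ letters. So the order of the rotation on $\Omega_\ell(X)$ divides $e'\cdot(4e)!$, and hence divides $L$.
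\end{proof}

\begin{prop}\label{prop_words}
There are elements $w_a,w_b\in F_2$ and an integer $\ell_0$, depending only on $e$ and $k$, with the following property. For every pointed cover $X$ and every $\ell\ge\ell_0$, we have $|P|\ge r_1$, and
$$\gamma T\gamma^{-1}T^{-1}=w_\gamma\quad\text{in }\Sym(\Omega_\ell(X)),\qquad\text{for }\gamma=a,b.$$
\end{prop}
\begin{proof}
We first work in a model which does not depend on $X$. Let
$$\widetilde W=\{(t,z)\in E^\circ\times\CC:u(z)\ne t\}.$$
It is a fiber bundle over $E^\circ$ with section $z=0$. So $\pi_1(\widetilde W)=\widetilde R\rtimes F_2$, where $\widetilde R=\pi_1(\CC-u^{-1}(t_0),0)$. Write $T\in\widetilde R$ also for the meridian along $[0,z_0]$.

\smallskip
\textbf{Claim.} The meridians of $\widetilde R$ are exactly the elements $\gamma T\gamma^{-1}$ with $\gamma\in F_2$.
\smallskip

The map $(t,z)\mapsto t-u(z)$ induces a homomorphism $\phi:\pi_1(\widetilde W)\to F_2$, which is the identity on $F_2$ and sends $T$ to $c$. On the fiber, this map is an orientation preserving covering $\CC-u^{-1}(t_0)\to E^\circ$, unramified at the punctures. So $\phi$ is injective on $\widetilde R$, and maps the meridians bijectively onto the conjugates of $c$. The claim follows, since $\gamma T\gamma^{-1}$ lies in $\widetilde R$ and maps to $\gamma c\gamma^{-1}$.

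Choose a closed disc $\Delta\subset\CC$ centered at 0, with at least $r_1$ points of $u^{-1}(t_0)$ in its interior and none on its boundary. Take it so large that $T$, $aTa^{-1}$ and $bTb^{-1}$ are represented by meridians $T,\mu_a,\mu_b$ in $\Delta$. Let $\Theta$ be the set of \S\ref{s_hurwitz} for $\Delta$, with $x=0$. For $\gamma\in\{a,b\}$, Proposition \ref{prop_disc} gives meridians $\mu_1,\dots,\mu_h$ in $\Delta$ such that
\begin{equation}\label{eq_local}
\mu_\gamma T^{-1}=\mu_1^L\cdots\mu_h^L\quad\text{in }\Sym(\Theta).
\end{equation}
By the claim there are $\gamma_j\in F_2$ such that in $\pi_1(\widetilde W)$ we have
\begin{equation}\label{eq_conjugates}
\mu_\gamma=\gamma T\gamma^{-1},\qquad\mu_j=\gamma_jT\gamma_j^{-1}\quad(1\le j\le h).
\end{equation}
Put $w_\gamma=\prod_{j=1}^h\gamma_jc^L\gamma_j^{-1}$. The relations (\ref{eq_conjugates}), for both values of $\gamma$, are realized by finitely many homotopies. Choose $\ell_0$ so that these homotopies and $\Delta$ lie in the region $|z|<\ell_0/2$.

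Now let $X$ be a pointed cover and $\ell\ge\ell_0$. The map $(t,z)\mapsto(t,\iota(z))$ sends the part of $\widetilde W$ where $|z|<\ell/2$ into $W$, compatibly with the sections. So (\ref{eq_conjugates}) holds in $\pi_1(W)$. Every element of $\Omega_\ell(X)$ is represented by a homomorphism whose restriction to $\iota(\Delta)$ lies in $\Theta$. By van Kampen's theorem, a braid supported in $\iota(\Delta)$ which acts trivially on $\Theta$ acts trivially on $\Omega_\ell(X)$. So (\ref{eq_local}) holds in $\Sym(\Omega_\ell(X))$. Combining these relations with Lemma \ref{lemma_power} gives the result.
\end{proof}

\subsection{Monodromy and ramification}
We now use the other projection $W\to X$. Over $X^\circ=X-f_\ell^{-1}(O)$ it is a fiber bundle, whose fiber over $x$ is the twice punctured torus $W_x=E^\circ-f_\ell(x)$.

\begin{pt}\label{pt_slide}
Let $t_1=u(z_0/2)$ and $x\in f_\ell^{-1}(t_1)$. The group $\pi_1(W_x,t_0)$ is free on $a,b,\tau$, where $\tau$ follows the segment from $t_0$ towards $t_1$, circles $t_1$ positively, and returns. Lift the segment from $O$ to $t_0$ to an arc $\delta$ through $x$. It joins a point $\bar x\in f_\ell^{-1}(O)$ to a point of $P$.

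Move the base point of $W$ from $(t_0,x)$ to $(t_0,\bar x)$ along $\delta$. The loops $a,b,c$ avoid the segment from $O$ to $t_1$, so they become the same loops in $E^\circ\times\{\bar x\}$. The loop $\tau$ becomes the meridian $T_\delta$. Indeed, $f_\ell$ is a trivial cover over a small disc containing the segment from $t_1$ to $t_0$, and in a disc, moving one of two points around the other is homotopic to moving the second around the first.
\end{pt}

\begin{prop}\label{prop_monodromy}
If $\ell\ge\ell_0$, then $F_2$ acts fully on $\Omega_\ell(X)$.
\end{prop}
\begin{proof}
The group $\pi_1(W)$ contains the image of $\pi_1(X-P,o)$, so it acts fully by Proposition \ref{prop_full}(3).

We show that $J=\langle F_2,T\rangle$ is normal in $\pi_1(W)$, by the usual argument for a general fiber (cf.\ \cite[Lemma 1.5]{Nor83}). Let $W^\circ\subset W$ be the preimage of $X^\circ$, and let $x=\iota(z_0/2)$. The image of $\pi_1(W_x)$ is normal in $\pi_1(W^\circ)$. The latter group surjects onto $\pi_1(W)$, since $W^\circ$ is the complement of a divisor. So the image of $\pi_1(W_x)$ in $\pi_1(W)$ is normal. By \ref{pt_slide} this image is $J$.

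By Proposition \ref{prop_full}(1), $T^L$ acts nontrivially. Hence $J$ acts fully. Let $Q$ be the image of $F_2$ in $\Sym(\Omega_\ell(X))$. By Proposition \ref{prop_words}, $T\gamma^{-1}T^{-1}=\gamma^{-1}w_\gamma\in Q$ for $\gamma=a,b$. So $Q$ is normal in the image of $J$. It is nontrivial, because it contains $c^L=T^L$. Therefore it contains the alternating group.
\end{proof}

\begin{prop}\label{prop_recover}
Let $X,X'$ be pointed covers and $\ell\ge\ell_0$. If the $F_2$-sets $\Omega_\ell(X)$ and $\Omega_\ell(X')$ are isomorphic, then $X$ and $X'$ have the same ramification function.
\end{prop}
\begin{proof}
For $x\in X^\circ$, let $\Omega_x\to W_x$ be the restriction of our covering space of $W$. We use primes for the objects attached to $X'$.

\smallskip
\textbf{Claim.} Let $x\in f_\ell^{-1}(t_1)$. The ramification index $e'$ at $\bar x$ is the least $j\ge1$ such that $c^j$ and $\tau$ commute in the monodromy group of $\Omega_x$.
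\smallskip

Move $x$ to $\bar x$ as in \ref{pt_slide}, so that $\tau$ becomes $T_\delta$. The arc $\delta$ is one of the $e'$ radial arcs from $\bar x$ to the nearby points of $P$. The braid $c$ is represented by a homeomorphism which rotates a disc containing these arcs through the angle $2\pi/e'$. Conjugation by $c$ therefore permutes the $e'$ radial meridians cyclically. By Proposition \ref{prop_full}(2), no two of them act in the same way. This proves the claim.

Let $\theta:\Omega_\ell(X)\to\Omega_\ell(X')$ be an isomorphism of $F_2$-sets. The words $w_a,w_b$ of Proposition \ref{prop_words} are the same for $X$ and $X'$. So $\theta T\theta^{-1}$ and $T'$ induce the same automorphism of the image of $F_2$ in $\Sym(\Omega_\ell(X'))$. By Proposition \ref{prop_monodromy} this image has trivial centralizer, and hence $\theta T\theta^{-1}=T'$. Put $x_0=\iota(z_0/2)$ and $x_0'=\iota'(z_0/2)$. By \ref{pt_slide}, $\theta$ gives an isomorphism $\Omega_{x_0}\cong\Omega'_{x_0'}$ of covers of $E^\circ-t_1$.

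Let $\gamma$ be a loop in $E^\circ$ based at $f(x_0)=u(z_0/2\ell)$. After a homotopy it avoids $E[\ell]$, so that $\beta=[\ell]\circ\gamma$ is a loop in $E^\circ$ based at $t_1$. Let $x_s$ and $x_s'$, for $0\le s\le1$, be the lifts of $\gamma$ through $f$ and $f'$ starting at $x_0$ and $x_0'$. The families $\Omega_{x_s}$ and $\Omega'_{x_s'}$ are covering spaces of
$$\{(t,s)\in E^\circ\times[0,1]:t\ne\beta(s)\},$$
which is a fiber bundle over $[0,1]$. They are isomorphic at $s=0$, and hence also at $s=1$. By the claim, the ramification indices at $\bar x_1$ and $\bar x_1'$ are equal. Since $\gamma$ was arbitrary, the two ramification functions agree by \ref{pt_meaning}.
\end{proof}

\section{Modular curves as components of $\mM(A_n)$}
In this section we assemble the preceding results and give the applications.

\subsection{The main theorem}
\begin{thm}\label{thm_main}
There is an infinite set $\nN$ of positive integers with the following property. Let $\yY\to\mM(1)$ be any finite \'etale cover over $\QQ$. For all but finitely many $n\in\nN$, there is an open and closed immersion $\yY\hookrightarrow\mM(A_n)$ over $\mM(1)$, whose composition with $\mM(A_n)\to\mM(A_n)^{\mathrm{abs}}$ is again an open and closed immersion.
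\end{thm}
\begin{proof}
We first show that for a given $\yY$, with fiber $Y$, there are arbitrarily large $n$ which work. Take pointed covers $(X_y,f_y,o_y)$ as in Proposition \ref{prop_seeds}, of degree $d$ and genus $g\ge3$. By \ref{pt_family} they form a family over $\yY$. Let $e$ bound their ramification indices. Choose a prime $k>\max(4e,12)$ with $k\equiv1\pmod3$, and an integer $\ell\ge\ell_0$. Put $m=\ell^2d$. We obtain a morphism over $\QQ$
$$\eE^\circ_\yY\to\mM_{g,[m],1},\qquad(y,t)\mapsto\big(X_y,\;([\ell]\circ f_y)^{-1}(t),\;o_y\big).$$

Let $n$ be the degree of the Hurwitz cover of $\mM_{g,[m],1}$. By Proposition \ref{prop_full}, $n\ge7$, and $n$ tends to infinity with $\ell$. By Proposition \ref{prop_sign}, the Hurwitz cover is the degree $n$ cover associated to an $A_n$-torsor on $\mM_{g,[m],1}$. Pull this torsor back to $\eE^\circ_\yY$. Its fiber over $y\in Y$ is given by a homomorphism $\varphi_y:F_2\to A_n$ whose associated $F_2$-set is $\Omega_\ell(X_y)$. By Proposition \ref{prop_monodromy}, $\varphi_y$ is surjective. So the torsor defines a morphism $\yY\to\mM(A_n)$ over $\mM(1)$, given on fibers by $y\mapsto[\varphi_y]$.

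Suppose that $\varphi_y$ and $\varphi_{y'}$ differ by an element of $\Aut(A_n)=S_n$. Then $\Omega_\ell(X_y)\cong\Omega_\ell(X_{y'})$ as $F_2$-sets. By Proposition \ref{prop_recover}, $X_y$ and $X_{y'}$ have the same ramification function, so $y=y'$ by Proposition \ref{prop_seeds}(1). Thus the maps from $\yY$ to $\mM(A_n)$ and to $\mM(A_n)^{\mathrm{abs}}$ are injective on fibers, and so both are open and closed immersions.

Finally, $\mM(1)$ has only countably many finite \'etale covers $\yY_1,\yY_2,\dots$ up to isomorphism. Choose $n_1<n_2<\cdots$ such that $n_i$ works for $\yY_1\sqcup\dots\sqcup\yY_i$, and let $\nN=\{n_1,n_2,\dots\}$.
\end{proof}

\subsection{Applications and remarks}
\begin{cor}\label{cor_groups}
Let $\Gamma\le\SL_2(\ZZ)$ have finite index. For all but finitely many $n\in\nN$ there is a surjection $\varphi:F_2\to A_n$ with
$$\Gamma=\Gamma_{[\varphi]}=\Stab_{\SL_2(\ZZ)}(\ker\varphi).$$
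In particular, $[\hH/\Gamma]$ is a connected component of $\mM(A_n)_\CC$, and $\Gamma$ is the Veech group of an origami with $n$ squares and monodromy group $A_n$.
\end{cor}
\begin{proof}
Choose an open subgroup $U\le\Lambda$ whose intersection with $\widehat{\SL_2(\ZZ)}$ is the closure of $\Gamma$. Apply Theorem \ref{thm_main} to the cover with fiber $\Lambda/U$, and let $[\varphi]$ be the image of the trivial coset. The classes of $\varphi$ modulo $\Inn(A_n)$ and modulo $\Aut(A_n)$ both have stabilizer $U$, which gives the two equalities. The Veech group of an origami is the stabilizer in $\SL_2(\ZZ)$ of the isomorphism class of its $F_2$-set \cite{Sch04}. Here this is the stabilizer of $\varphi$ modulo $S_n=\Aut(A_n)$.
\end{proof}

\begin{cor}\label{cor_curves}
Let $X$ be a smooth projective geometrically connected curve over a number field $K$. There is a dense open subscheme of $X$ which, for all but finitely many $n\in\nN$, is isomorphic as a $\QQ$-scheme to a connected component of $\mM(A_n)$. This component is a fine moduli scheme, and its field of constants is $K$.
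\end{cor}
\begin{proof}
Apply Theorem \ref{thm_main} to the open subscheme given by \ref{pt_belyi}.
\end{proof}

\begin{remark}\label{remark_all_n}
We do not know whether $\nN$ can be taken to be the set of all positive integers. For a fixed choice of pointed covers and of $k$, our degrees $n$ grow exponentially in $\ell^2$, so the construction is far from showing this. For $\yY=\mM(1)$, the theorem gives a surjection $F_2\to A_n$ whose kernel is preserved by $\SL_2(\ZZ)$ and by complex conjugation, and is therefore characteristic. A positive answer would thus imply Hanany's conjecture \cite{Han25} that every sufficiently large alternating group is a characteristic quotient of $F_2$.
\end{remark}

\end{document}
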